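\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\kk}{\mathcal{K}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{section}
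\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{On Euler systems supported on sparse sets of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Euler system method selects its auxiliary primes by the Chebotarev density theorem, in fields that depend on the Selmer group to be bounded. It therefore needs the Euler system to be given at essentially every prime of a Frobenius class. We show that, for primes with invertible Euler factor, this requirement can be replaced by a counting condition. The primes may be chosen arbitrarily, provided that for each $N$ the number of them with norm at most $X$ and congruent to $1$ modulo $p^N$ is $X^{1-o(1)}$ along some sequence of $X$. In particular they may have density zero. For residually irreducible representations satisfying the usual cohomological hypothesis we obtain the Selmer bound with no error term, its analogue for Euler systems of rank $r$, and the Iwasawa theoretic divisibility. As an example, we characterize cyclotomic units as the universal norms from any such set of primes.
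\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime and $k$ a number field with absolute Galois group $G_k$. Let $\Phi$ be a finite extension of $\QQ_p$, with valuation ring $\oo$, maximal ideal $\mm=(\pi)$ and residue field $\mathbb{F}$. Let $T$ be a free $\oo$-module of finite rank with a continuous, finitely ramified action of $G_k$, and put $T^*=\Hom(T,\pmb{\mu}_{p^\infty})$. An Euler system for $T$ is a family of classes $c_F\in H^1(F,T)$, compatible under corestriction up to Euler factors. Here $F$ runs over abelian extensions of $k$ whose tame ramification lies in a set of primes $\PP$. By the work of Kolyvagin \cite{kol}, Kato \cite{kato}, Perrin-Riou \cite{pr} and Rubin \cite{r00}, the divisibility of $c_k$ bounds a Selmer group of $T^*$.

This article is about the following question: \emph{how much must one know about $\PP$ for the bound to hold?} The existing theory asks for a great deal.
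\begin{itemize}
\item[(i)] In \cite{kato,pr,r00}, the set $\PP$ contains all but finitely many primes.
\item[(ii)] Mazur and Rubin \cite[\S3.5, (H.5)]{mr04} ask that $\PP$ contain every Kolyvagin prime of some level. Hypotheses of this kind persist in the higher rank theory \cite{buy,bss}.
\end{itemize}
The reason is that each auxiliary prime must have a prescribed Frobenius in a field cut out by Selmer classes and by derivatives of the Euler system. These fields are not known in advance. A set of primes can avoid the required Frobenius elements and still have positive density. The method has recently been extended in several directions \cite{bb,lz,nobig,rigid}, but we know of no earlier bound in which $\PP$ may be an arbitrary subset of positive density of the relevant primes.

We prove that a condition on the size of $\PP$, much weaker than positive density, is enough. We work with primes whose Euler factor is a unit. The local cohomology at such a prime vanishes, so Kolyvagin's derivative classes are of no use. The argument has three steps instead.
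\begin{enumerate}
\item A character $\psi$ ramified in $\PP$ gives a first order twist of $T$. The obstruction to lifting Selmer classes to this twist is a pairing $\langle\,,\,\rangle_\psi$, and the classes of an Euler system are unobstructed (\S\ref{subsec:pairing}).
\item We have no control over these pairings for an arbitrary $\PP$. So we first twist by a character for which the pairing is zero, ramified at two primes $q,q'\in\PP$. The pairings for the twisted module are then values of characters of a fixed number field, and we compute these characters on the inertia groups above $q$. A large sieve argument provides a $q$ for which these inertia groups are generated by Frobenius elements of primes in $\PP$ (\S\ref{subsec:sieve}, \S\ref{subsec:choose}).
\item Two such twists give enough pairings to run an induction on the length of the dual Selmer group (\S\ref{subsec:overk}).
\end{enumerate}

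Several of the ingredients are known. The pairing in (1) is of the same type as the height pairings of Mazur and Tate \cite{mt} and Nekov\'a\v{r} \cite{nek}. It is a case of the generalized Cassels--Tate pairing \cite{flach,ms}. Computing such pairings from Frobenius elements in nilpotent extensions goes back to R\'edei, and is central to the work of Smith \cite{smith}. Primes with trivial local cohomology are the \emph{silent} primes of \cite{mr18}, and primes with invertible Euler factor are used by Kriz and Nordentoft \cite{kn} to build norm compatible families. The induction in (3) is modelled on Kolyvagin's, as presented in \cite[Chapter V]{r00}. For Euler systems of rank $r$ we use the contraction of Rubin \cite{ru96} and Perrin-Riou \cite{pr}, with the local functionals and the modified Selmer structure of B\"uy\"ukboduk \cite{buy}.

\subsection{Notation and Hypotheses}
Let $S$ be a finite set of places of $k$ containing the infinite places, the primes above $p$ and the primes where $T$ ramifies. Since $p$ is odd, the infinite places will play no role. For a place $v$ we write $G_v\subset G_k$ for a decomposition group. For a prime $\ell$ we write $\Fr_\ell\in G_\ell$ for an arithmetic Frobenius and $\Nm\ell$ for its norm. For a finite set of places $\Sigma$, let $G_\Sigma$ be the Galois group of the maximal extension of $k$ unramified outside $\Sigma$. We write $M^*$ for the Cartier dual of $M$ and $M^\vee$ for its Pontryagin dual.

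A \emph{Selmer structure} $\FF$ is a choice of $\oo$-submodules $H^1_\FF(k_v,T)\subset H^1(k_v,T)$ for $v\in S$. Outside $S$ we use the unramified classes. The orthogonal complements under local duality define the dual Selmer group $H^1_{\FF^*}(k,T^*)$.

For $\ell\notin S$ set $P_\ell(x)=\det(1-\Fr_\ell^{-1}x\mid\Hom_\oo(T,\oo)(1))$, and for $N\geq1$ set
$$\cS_N=\{\ell\notin S:\ \Nm\ell\equiv1 \bmod p^N,\ \ P_\ell(1)\in\oo^\times\}.$$
When $\Nm\ell\equiv 1\bmod p$, the second condition says that $\Fr_\ell$ has no eigenvalue $1$ on $T/\mm T$, or equivalently on $T^*[\mm]$. We say that a set of primes $\cQ$ has \emph{full exponent} if
$$\limsup_{X\to\infty}\frac{\log\#\{\ell\in\cQ:\Nm\ell\leq X\}}{\log X}=1.$$

Fix a set of primes $\PP$. Our hypotheses are the following.
\begin{itemize}
\item[(\textbf{H.1})] The $\mathbb{F}[G_k]$-module $T/\mm T$ is absolutely irreducible.
\item[(\textbf{H.2})] $H^1(k(T,\pmb{\mu}_{p^\infty})/k,\,T/\mm T)=H^1(k(T,\pmb{\mu}_{p^\infty})/k,\,T^*[\mm])=0$.
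\item[(\textbf{H.S})] (\emph{Saturation}) $H^1(k_v,T)/H^1_\FF(k_v,T)$ is torsion-free for all $v\in S$.
\item[(\textbf{H.P})] (\emph{Size of $\PP$}) $\PP\subset\cS_1$, and $\PP\cap\cS_N$ has full exponent for every $N$.
\end{itemize}

\begin{rem}
The first two hypotheses are (H.1) and (H.3) of \cite[\S3.5]{mr04}. We do not assume that there is a $\tau$ with $T/(\tau-1)T$ of rank one. Suppose some element of $G_{k(\pmb{\mu}_{p^\infty})}$ acts on $T/\mm T$ as a scalar other than $1$. Then \textbf{H.2} holds, and every $\cS_N$ has positive density. Hypothesis \textbf{H.S} holds for the relaxed conditions and for the Bloch--Kato conditions.
\end{rem}

\begin{rem}
Suppose every $\cS_N$ has positive density. Then \textbf{H.P} holds for each of the following subsets of $\cS_1$:
\begin{itemize}
\item[(a)] any set that meets each $\cS_N$ in a set of positive upper density, or merely in a set with $\sum1/\Nm\ell=\infty$;
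\item[(b)] the primes with norm in $\bigcup_j[X_j,2X_j]$, however fast $X_j\to\infty$;
\item[(c)] at least one part of any finite partition of $\cS_1$.
\end{itemize}
It also holds for many sets with $\sum1/\Nm\ell<\infty$.
\end{rem}

Let $\CC$ be the collection of finite abelian $p$-extensions $F/k$ that are unramified outside $\PP$ and in which every place of $S$ splits completely. Put $\Delta_F=\Gal(F/k)$. By Shapiro's lemma, $H^1(F,T)=H^1(k,T\otimes\oo[\Delta_F])$. Let $H^1_\FF(F,T)$ consist of the classes that are unramified outside $S\cup\PP$ and whose localization at each $v\in S$ lies in $H^1_\FF(k_v,T)\otimes\oo[\Delta_F]$.

\begin{define}\label{def:ES}
An \emph{Euler system for $(T,\FF,\PP)$} is a family of classes $c_F\in H^1_\FF(F,T)$, $F\in\CC$, such that for $F\subset F'$
\begin{equation}\label{eq:ES}
\Cor_{F'/F}\,c_{F'}=\prod_\ell P_\ell(\Fr_\ell^{-1})\,c_F .
\end{equation}
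The product is over the primes that ramify in $F'$ but not in $F$. We put
$$\ind(c_k)=\sup\{j: c_k\in\pi^jH^1_\FF(k,T)\}.$$
An \emph{Euler system of rank $r$} is a family $c_F\in\wedge_0^rH^1_\FF(F,T)$ satisfying \eqref{eq:ES}. Here, as in \cite{ru96}, $\wedge^r_0H$ is the set of elements of $\Phi\otimes\wedge^r_{\oo[\Delta_F]}H$ on which $\varphi_1\wedge\dots\wedge\varphi_r$ takes a value in $\oo[\Delta_F]$, for all $\varphi_i\in\Hom_{\oo[\Delta_F]}(H,\oo[\Delta_F])$.
\end{define}

\subsection{Statements of the Main Results}
Assume \textbf{H.1}, \textbf{H.2}, \textbf{H.S} and \textbf{H.P}.

\begin{thma}[Theorem \ref{thm:main}]
For every Euler system $\{c_F\}$ for $(T,\FF,\PP)$,
$$\len_\oo H^1_{\FF^*}(k,T^*)\leq\ind(c_k).$$
\end{thma}

Now let $\GG\supset\FF$ be a second Selmer structure satisfying \textbf{H.S}. Suppose that the free $\oo$-module $H^1_s=\bigoplus_{v\in S}H^1_\GG(k_v,T)/H^1_\FF(k_v,T)$ has rank $r\geq1$. Write $\mathrm{loc}^s$ for the localization map to $H^1_s$ and for its $r$-th exterior power.

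\begin{thmb}[Theorem \ref{thm:rankr}]
For every Euler system $\{c_F\}$ of rank $r$ for $(T,\GG,\PP)$,
$$\#H^1_{\FF^*}(k,T^*)\leq[\wedge^rH^1_s:\oo\cdot\mathrm{loc}^s(c_k)].$$
\end{thmb}

The main example is that in which $\FF$ is the Bloch--Kato structure and $\GG$ is relaxed at $p$. Theorem \ref{thm:iw} gives the corresponding divisibility over the cyclotomic $\ZZ_p$-extension, including the $\mu$-invariant. Corollary \ref{cor:units} treats cyclotomic units, for which the bound in Theorem A is attained.

\begin{rem}
These results do not answer the question above for every set of primes. We prove nothing for primes whose Euler factor is not a unit, so the theorems are empty for those $T$ with $\cS_1=\emptyset$. We also do not reach sets with counting function $X^\theta$ for a given $\theta<1$.
\end{rem}

\section{Preliminaries: Twists and their Selmer groups}\label{sec:prelim}

Throughout \S\ref{sec:prelim} and \S\ref{sec:twists} we assume \textbf{H.1}, \textbf{H.2} and \textbf{H.S}. We fix integers $\nu,N\geq1$ with $p^N\in\mm^\nu$, and in place of \textbf{H.P} we assume that
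\begin{equation}\label{eq:standing}
\PP\subset\cS_N\text{ has full exponent, and the ring of $S$-integers of $k$ is principal.}
\end{equation}
Let $\kk$ be the compositum of the fields in $\CC$ of exponent dividing $p^N$, and put
$$\Psi=\Hom_{\mathrm{cont}}(\Gal(\kk/k),\ZZ/p^N),\qquad \Omega=k(T,\pmb{\mu}_{p^\infty})\cdot\kk .$$
We write $\pmb{\mu}=\pmb{\mu}_{p^N}$ additively, and fix an isomorphism of groups $\log:\pmb{\mu}\to p^{-N}\ZZ/\ZZ$.

\subsection{Local conditions on twists}

\begin{define}
A \emph{twist} is a pair $(R,\chi)$. Here $R$ is a finite commutative local $\oo$-algebra with residue field $\mathbb{F}$ which is a free $\oo/\mm^\nu$-module, and $\chi:\Gal(\kk/k)\to R^\times$ is a continuous character. For a finite $R$-module $W$, let $T_W=T\otimes_\oo W$, with the action $g(t\otimes w)=gt\otimes\chi(g)w$.
\end{define}

For $v\in S$ the character $\chi$ is trivial on $G_v$, and we let $H^1_\FF(k_v,T_W)$ be the image of $H^1_\FF(k_v,T)\otimes W$. For $v\notin S$ we use the unramified classes. We give $T_W^*$ the orthogonal conditions. For $M=T_W$ or $T_W^*$, we denote the local conditions by $H^1_\FF(k_v,M)$ and the Selmer group by $\Sel(M)$. This is a finite $R$-module, functorial in $W$. The pairing $M\times M^*\to\pmb{\mu}$ is written $(\,,\,)$.

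We use Poitou--Tate duality in two forms (\cite[Theorem I.4.10]{milne}, \cite[Theorem 2.3.4]{mr04}). Let $M$ be any finite $G_k$-module of odd order, with local conditions that are unramified almost everywhere. First, the sequence
\begin{equation}\label{eq:PT}
H^1(k,M)\lra\bigoplus_vH^1(k_v,M)/H^1_\FF(k_v,M)\lra\Sel(M^*)^\vee
\end{equation}
is exact. Second, the group of everywhere locally trivial classes in $H^2(k,M)$ is dual to the group of everywhere locally trivial classes in $H^1(k,M^*)$.

\begin{lemma}\label{lem:basic}
Let $M=T_W$ or $T_W^*$.
\begin{itemize}
\item[(i)] $H^i(k_\ell,M)=0$ for all $\ell\in\PP$ and all $i$. In particular $H^0(k,M)=0$.
\item[(ii)] The restriction map $H^1(k,M)\to\Hom(G_\Omega,M)$ is injective.
\item[(iii)] A class in $H^2(k,M)$ that is everywhere locally trivial is zero.
\end{itemize}
\end{lemma}

\begin{proof}
All composition factors of the $\oo[G_k]$-module $M$ are isomorphic to one module $\overline M$, which is $T/\mm T$ or $T^*[\mm]$. For $\ell\in\PP$ we have $H^0(k_\ell,\overline M)=H^0(k_\ell,\overline M^*)=0$. Local duality and the local Euler characteristic formula give (i) for $\overline M$, and hence for $M$.

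The subgroup $\Gal(\Omega/k(T,\pmb{\mu}_{p^\infty}))$ of $\Gal(\Omega/k)$ is central, and $H^0(k,\overline M)=0$. So \textbf{H.2} and inflation-restriction give $H^1(\Omega/k,\overline M)=0$. Therefore $H^1(\Omega/k,M)=0$, which proves (ii).

By the Chebotarev theorem, an everywhere locally trivial class in $H^1(k,M^*)$ vanishes on the kernel of the action on $M^*$. It is then zero by (ii), and (iii) follows by duality.
\end{proof}

For $a\in H^1(k,M)$ and $\gamma\in G_\Omega$, the value $a(\gamma)$ does not depend on the choice of cocycle. It satisfies $a(g\gamma g^{-1})=g\,a(\gamma)$ for all $g\in G_k$.

\subsection{Twisting an Euler system}\label{subsec:depth}
Call a family $c_F\in H^1_\FF(F,T)$ \emph{norm coherent} if $\Cor_{F'/F}c_{F'}=c_F$ for all $F\subset F'$ in $\CC$. The ring $\oo[\Delta_F]$ is local, so $P_\ell(\Fr_\ell^{-1})$ is a unit in it for every $\ell\in\PP$. Given an Euler system, divide $c_F$ by the product of these units over the primes that ramify in $F$. The result is a norm coherent family with the same $c_k$. It therefore suffices to consider norm coherent families, and we fix one.

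Let $(R,\chi)$ be a twist. Choose $F\in\CC$ through which $\chi$ factors, and let $c_\chi\in\Sel(T_R)$ be the image of $c_F$ under $\chi:\oo[\Delta_F]\to R$. It does not depend on $F$, and it is compatible with homomorphisms of twists. Define the \emph{depth} $d(R,\chi)$ as the largest $j\leq\nu$ such that $c_\chi$ maps to zero in $H^1(k,T_{R/\pi^j})$.

\begin{lemma}\label{lem:divide}
Suppose $d=d(R,\chi)<\nu$. There is a unique class $c_\chi^\circ\in H^1(k,T_{R/\pi^{\nu-d}})$ that maps to $c_\chi$ under $\pi^d:R/\pi^{\nu-d}\to R$. It lies in $\Sel(T_{R/\pi^{\nu-d}})$, and there is a $\gamma_0\in G_\Omega$ with $c_\chi^\circ(\gamma_0)\not\equiv0\bmod\pi$.
\end{lemma}

\begin{proof}
Existence and uniqueness follow from the cohomology of
$$0\lra T_{R/\pi^{\nu-d}}\lra T_R\lra T_{R/\pi^d}\lra0$$
and Lemma \ref{lem:basic}(i). By the maximality of $d$, the image of $c^\circ_\chi$ in $H^1(k,T_{R/\pi})$ is non-zero. Lemma \ref{lem:basic}(ii) then gives $\gamma_0$.

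It remains to check the local conditions. They are vacuous in $\PP$, and they hold outside $S\cup\PP$ because the modules are unramified there. At $v\in S$ the sequence is a direct sum of copies of the one for $R=\oo/\mm^\nu$. So suppose that $x\in H^1(k_v,T/\pi^{\nu-d})$ and $f\in H^1_\FF(k_v,T)$ have the same image in $H^1(k_v,T/\pi^\nu)$. Then $f$ vanishes modulo $\pi^d$, so $f=\pi^df'$, and $f'\in H^1_\FF(k_v,T)$ by \textbf{H.S}. The difference between $x$ and the image of $f'$ comes from $H^0(k_v,T/\pi^d)$. It is therefore the image of a torsion class of $H^1(k_v,T)$, and such a class lies in $H^1_\FF(k_v,T)$ by \textbf{H.S}.
\end{proof}

\section{First order twists and their obstructions}\label{sec:twists}

\subsection{The obstruction pairing}\label{subsec:pairing}
Let $(R,\chi)$ be a twist and let $M=T_W$ or $T_W^*$. We view an element $\psi\in R\otimes\Psi$ as an additive character $G_k\to R$. Let $M[\psi]=M\oplus yM$, where $y^2=0$, with the action
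$$g(m_0+ym_1)=gm_0+y\big(gm_1+\psi(g)\,gm_0\big).$$
For $M=T_W$ this is the module $T_{W\otimes_RR'}$ attached to the twist
$$(R',\chi')=\big(R[y]/(y^2),\ \chi\cdot(1+y\psi)\big).$$
The pairing $(m_0+ym_1,n_0+yn_1)=(m_0,n_1)+(m_1,n_0)$ identifies $M[\psi]^*$ with $M^*[-\psi]$. We call the map $y\mapsto0$ \emph{reduction}, and we say that $a\in\Sel(M)$ \emph{lifts} if it is the reduction of a class in $\Sel(M[\psi])$.

For every place $v$, reduction maps $H^1_\FF(k_v,M[\psi])$ onto $H^1_\FF(k_v,M)$. Moreover, the inverse image of $H^1_\FF(k_v,M[\psi])$ under $y:M\to M[\psi]$ is $H^1_\FF(k_v,M)$. Indeed, for $v\in S$ both $M[\psi]$ and its local condition are direct sums. For $v\in\PP$ all the groups vanish, and elsewhere the modules are unramified.

Let $a\in\Sel(M)$. By the previous paragraph, its image in $H^2(k,M)$ under the connecting map is everywhere locally trivial. By Lemma \ref{lem:basic}(iii), $a$ is the reduction of some $\tilde a\in H^1(k,M[\psi])$. For each $v$ there is a unique $t_v\in H^1(k_v,M)/H^1_\FF(k_v,M)$ with $\tilde a\equiv yt_v$ modulo $H^1_\FF(k_v,M[\psi])$. For $b\in\Sel(M^*)$ put
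$$\langle a,b\rangle_\psi=\sum_v\inv_v(t_v\cup b)\in\QQ/\ZZ.$$
Changing $\tilde a$ changes $(t_v)$ by an arbitrary global class. So by \eqref{eq:PT} the pairing is well defined, and
\begin{equation}\label{eq:lift}
a\text{ lifts}\iff\langle a,b\rangle_\psi=0\text{ for all }b\in\Sel(M^*).
\end{equation}

We now compute the pairing. Let $\Sigma$ be a finite set with $S\subset\Sigma\subset S\cup\PP$, outside which $M$ is unramified. Represent $a$ and $b$ by cocycles on $G_\Sigma$. The class of $a\cup b$ in $H^2(G_\Sigma,\pmb{\mu})$ is locally trivial. The ring of $\Sigma$-integers is principal, so this class is zero. Choose a cochain $\varepsilon:G_\Sigma\to\pmb{\mu}$ with $d\varepsilon=a\cup b$, that is,
\begin{equation}\label{eq:eps}
\varepsilon(gh)=\varepsilon(g)+g\varepsilon(h)-(a(g),g\,b(h)).
\end{equation}
Let $\ell\in\PP$. By Lemma \ref{lem:basic}(i) there is a unique $\beta_\ell\in M^*$ with $b(g)=g\beta_\ell-\beta_\ell$ on $G_\ell$. Put
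$$\varepsilon_\ell=\varepsilon+a\cup\beta_\ell,\qquad\text{so that}\qquad\varepsilon_\ell(g)=\varepsilon(g)+(a(g),g\beta_\ell)\quad(g\in G_\ell).$$
This is a cocycle. Since $\pmb{\mu}\subset k_\ell$, it is a homomorphism $G_\ell\to\pmb{\mu}$. It is unramified if $\ell\notin\Sigma$.

\begin{prop}\label{prop:formula}
Let $\psi=\sum_jr_j\psi_j$ with $r_j\in R$ and $\psi_j\in\Psi$. Let $\varepsilon^{(j)}$ be a cochain as above for the pair $(r_ja,b)$. Then
$$\langle a,b\rangle_\psi=\sum_j\sum_{\ell\in\PP}\inv_\ell\big(\psi_j\cup\varepsilon^{(j)}_\ell\big).$$
\end{prop}

\begin{proof}
Represent $\tilde a$ by a cocycle $a+ya_1$. The cocycle condition reads $da_1=-\psi\cup a$. Hence
$$\omega=a_1\cup b-\sum_j\psi_j\cup\varepsilon^{(j)}$$
is a $2$-cocycle on $G_k$ with values in $\pmb{\mu}$, and $\sum_v\inv_v\omega=0$. We compute each term.

If $v\in S$, then every $\psi_j$ vanishes on $G_v$ and $a_1$ represents $t_v$. So $\inv_v\omega=\inv_v(t_v\cup b)$.

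If $v\notin S\cup\PP$, choose an unramified cocycle $a+ya_1^{\mathrm{ur}}$ on $G_v$. Then $a_1-a_1^{\mathrm{ur}}$ represents $t_v$, and $\omega-(a_1-a_1^{\mathrm{ur}})\cup b$ is inflated from $\widehat\ZZ$. So again $\inv_v\omega=\inv_v(t_v\cup b)$.

If $v=\ell\in\PP$, then $t_\ell=0$. On $G_\ell$ we have $d(a_1\cup\beta_\ell)=-\psi\cup a\cup\beta_\ell-a_1\cup b$. So $\omega$ is cohomologous to $-\sum_j\psi_j\cup\varepsilon_\ell^{(j)}$. Summing over all $v$ gives the formula.
\end{proof}

\begin{cor}\label{cor:formal}
\begin{itemize}
\item[(i)] $\langle a,b\rangle_\psi$ is additive in $\psi$, and $\langle a,b\rangle_{r\psi}=\langle ra,b\rangle_\psi$ for $r\in R$.
\item[(ii)] If $\iota:T_{W_1}\to T_W$ comes from a map of $R$-modules, then $\langle\iota a,b\rangle_\psi=\langle a,\iota^*b\rangle_\psi$.
\item[(iii)] A class $b\in\Sel(M^*)$ lifts to $\Sel(M[\psi]^*)$ if and only if $\langle a,b\rangle_\psi=0$ for all $a\in\Sel(M)$.
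\end{itemize}
\end{cor}

\begin{proof}
Parts (i) and (ii) can be read off from Proposition \ref{prop:formula}. For (iii), note that the cochain $\varepsilon^t(g)=-\varepsilon(g)-(a(g),b(g))$ satisfies $d\varepsilon^t=b\cup a$. Write $a(g)=g\alpha_\ell-\alpha_\ell$ on $G_\ell$. Then
$$\varepsilon^t_\ell(g)+\varepsilon_\ell(g)=(\alpha_\ell,b(g))+(a(g),g\beta_\ell)=(g\alpha_\ell,g\beta_\ell)-(\alpha_\ell,\beta_\ell)=0.$$
Hence $\langle b,a\rangle_{-\psi}=\langle a,b\rangle_\psi$, and we apply \eqref{eq:lift} to $M^*$.
\end{proof}

\subsection{A large sieve argument}\label{subsec:sieve}
The next lemma takes the place of the Chebotarev theorem in the choice of auxiliary primes.

\begin{lemma}\label{lem:sieve}
Let $E/k$ be a finite extension and $\Sigma_1\supset S$ a finite set of places of $k$. Let $\cQ$ be a set of primes outside $\Sigma_1$ of full exponent. Suppose that for each $\ell\in\cQ$ we are given a prime $\mathfrak l$ of $E$ above $\ell$ with $\Nm\mathfrak l=\Nm\ell$. For $q\in\cQ$, let $A_q$ be the Galois group of the maximal abelian extension of $E$ of exponent dividing $p^N$ that is unramified outside the places above $\Sigma_1\cup\{q\}$.

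Then there is a $q\in\cQ$ such that every element of every inertia subgroup of $A_q$ above $q$ is a finite sum
$$\sum_{\ell\in\cQ\smallsetminus\{q\}}m_\ell\Fr_{\mathfrak l}\qquad\text{with }m_\ell\in\ZZ,\quad\sum m_\ell=0.$$
\end{lemma}

\begin{proof}
These sums form a subgroup of $A_q$. Suppose the lemma is false. Then for each $q\in\cQ$ there is a complex character $\xi_q$ of $A_q$ that is ramified above $q$ and takes one and the same value $z_q$ at all $\Fr_{\mathfrak l}$ with $\ell\neq q$. Its order is bounded and $q\nmid p$. So $\xi_q$ is a ray class character modulo $\mathfrak f_0\,q\oo_E$, with $\mathfrak f_0$ independent of $q$. For $q_1\neq q_2$ the character $\xi_{q_1}\overline{\xi}_{q_2}$ is ramified above $q_1$, hence is not principal.

Put $n=[E:\QQ]$. We use a weak form of Landau's version of the P\'olya--Vinogradov inequality \cite{landau}: for every non-principal ray class character $\xi$ modulo $\mathfrak f$ and every $Z\geq1$,
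\begin{equation}\label{eq:landau}
\sum_{\Nm\mathfrak a\leq Z}\xi(\mathfrak a)\ll_E\Nm\mathfrak f\cdot Z^{1-1/(n+1)}.
\end{equation}
Let $h=(n+1)(2n+1)$ and $\delta=1/(h+2)$. Since $\cQ$ has full exponent, there are arbitrarily large $X$ for which $\cQ$ contains two disjoint sets $\cQ_1,\cQ_2$, each consisting of $t=\lceil X^{1-\delta}\rceil$ primes of norm at most $X$. Consider
$$V=\sum_{\Nm\mathfrak a\leq X^h}\Big|\sum_{q\in\cQ_1}z_q^{-h}\xi_q(\mathfrak a)\Big|^2.$$
If $\mathfrak a$ is a product of $h$ distinct primes $\mathfrak l$ with $\ell\in\cQ_2$, the inner sum equals $t$. So $V\geq\binom th t^2$.

Now expand the square. Each diagonal term is $O(X^h)$. Each of the other terms involves a modulus of norm $O(X^{2n})$, so it is $O(X^{h-1})$ by \eqref{eq:landau}. Thus $V\ll tX^h+t^2X^{h-1}$, and
$$X^{h-h\delta}\ll\binom th\ll X^{h-1+\delta}.$$
The implied constants do not depend on $X$. Since $(h+1)\delta<1$, this is false for large $X$.
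\end{proof}

\subsection{Choosing the characters}\label{subsec:choose}

\begin{prop}\label{prop:link}
Let $M=T_W$. There is a $\psi_0\in\Psi$ such that $M'=M[\psi_0]$ has the following properties.
\begin{itemize}
\item[(i)] Reduction maps $\Sel(M')$ onto $\Sel(M)$, and $\Sel(M'^*)$ onto $\Sel(M^*)$.
\item[(ii)] Some $\sigma\in G_k$ acts on $M'$ as $1+y$ and on $M'^*$ as $1-y$.
\item[(iii)] For every $\gamma\in G_\Omega$ there is a $\psi\in\Psi$ such that
$$\langle a',b'\rangle_\psi=\log\,(a(\gamma),b(\gamma))$$
for all $a'\in\Sel(M')$ and $b'\in\Sel(M'^*)$. Here $a$ and $b$ are the reductions of $a'$ and $b'$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: a Frobenius class.} Let $\Sigma_0$ be the union of $S$ and the primes where $M$ ramifies. Choose cocycles on $G_{\Sigma_0}$ for all elements of the finite groups $\Sel(M)$, $\Sel(M^*)$ and $H^1(G_{\Sigma_0},\pmb{\mu})$. Choose also a cochain $\varepsilon$ on $G_{\Sigma_0}$ for each pair $(a,b)$. Let $L/k$ be a finite Galois extension, unramified outside $\Sigma_0$, such that these finitely many functions and the actions on $M$ and $\pmb{\mu}$ factor through $\Gal(L/k)$.

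Some part of any finite partition of $\PP$ has full exponent. So there are an element $g_0\in\Gal(L/k)$ and a subset $\cQ\subset\PP\smallsetminus\Sigma_0$ of full exponent such that $\Fr_\ell|_L=g_0$ for all $\ell\in\cQ$. Let $E\subset L$ be the fixed field of $g_0$. Then $\pmb{\mu}\subset E$, and $g_0-1$ is invertible on $M$ and on $M^*$. For $\ell\in\cQ$ we have $G_\ell\subset G_E$. So the choice of $G_\ell$ singles out a prime $\mathfrak l$ of $E$ with $\Nm\mathfrak l=\Nm\ell$, and $\Fr_\ell$ is a Frobenius at $\mathfrak l$.

\emph{Step 2: characters ramified in $\cQ$.} For $\ell\in\cQ$, local duality gives an isomorphism $\partial_\ell:H^1(k_\ell,\ZZ/p^N)/H^1_{\mathrm{ur}}\to\ZZ/p^N$ such that
$$\inv_\ell(\psi\cup\xi)=\partial_\ell(\psi)\cdot\log\xi(\Fr_\ell)\qquad\text{for all unramified }\xi\in H^1(k_\ell,\pmb{\mu}).$$
Let $m=(m_\ell)_{\ell\in\cQ}$ be a finitely supported family of integers with sum zero. For $\xi\in H^1(G_{\Sigma_0},\pmb{\mu})$ the value $\xi(\Fr_\ell)$ does not depend on $\ell\in\cQ$, so $\sum m_\ell\log\xi(\Fr_\ell)=0$. Apply \eqref{eq:PT} to $\ZZ/p^N$, with the zero condition at $\Sigma_0$. We obtain a character $\psi_m$ that is trivial on $G_v$ for $v\in\Sigma_0$, is unramified outside the support of $m$, and satisfies $\partial_\ell\psi_m=m_\ell$ for all $\ell\in\cQ$. In particular $\psi_m\in\Psi$.

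\emph{Step 3: the choice of $\psi_0$.} Fix $q'\in\cQ$. Apply Lemma \ref{lem:sieve} to $\Sigma_1=\Sigma_0\cup\{q'\}$ and $\cQ\smallsetminus\{q'\}$, and let $q$ be the resulting prime. Let $\psi_0=\psi_m$, where $m_q=1$, $m_{q'}=-1$ and all other $m_\ell$ are zero.

For $a\in\Sel(M)$, $b\in\Sel(M^*)$ and $\ell\in\cQ$, the value
$$\varepsilon_\ell(\Fr_\ell)=\varepsilon(g_0)+\big(a(g_0),\,g_0(g_0-1)^{-1}b(g_0)\big)$$
does not depend on $\ell$. So $\langle a,b\rangle_{\psi_0}=0$ by Proposition \ref{prop:formula}. Now (i) follows from \eqref{eq:lift} and Corollary \ref{cor:formal}(iii). Since $\partial_q\psi_0=1$, the inertia subgroup of $G_q$ contains an element $\sigma$ with $\psi_0(\sigma)=1$. This element satisfies (ii).

\emph{Step 4: a character of $G_E$.} Let $a'\in\Sel(M')$ and $b'\in\Sel(M'^*)$, with reductions $a$ and $b$. Put $\Sigma=\Sigma_0\cup\{q,q'\}$. The restrictions of $a$ and $b$ to $G_E$ are inflated from $\langle g_0\rangle$. They are trivial, because $g_0-1$ is invertible. So we may represent $a'$ and $b'$ by cocycles on $G_\Sigma$ with
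$$a'(G_E)\subset yM,\qquad b'(G_E)\subset yM^*.$$
Let $\varepsilon'$ be a cochain on $G_\Sigma$ with $d\varepsilon'=a'\cup b'$. The submodules $yM$ and $yM^*$ are orthogonal. So \eqref{eq:eps} shows that $\varepsilon'|_{G_E}$ is a homomorphism to $\pmb{\mu}$. It factors through the group $A_q$ of Lemma \ref{lem:sieve}.

For $\ell\in\cQ$, the element $\beta'_\ell$ that trivializes $b'$ on $G_\ell$ lies in $yM^*$, by Lemma \ref{lem:basic}(i). Hence $\varepsilon'_\ell=\varepsilon'|_{G_\ell}$. By \eqref{eq:standing} there are $\Sigma$-units with arbitrary valuations at $q$ and $q'$. Adding the Kummer cocycle of a suitable one to $\varepsilon'$, we may assume that $\varepsilon'_q$ and $\varepsilon'_{q'}$ are unramified. For $m$ supported on $\cQ\smallsetminus\{q,q'\}$, Proposition \ref{prop:formula} now gives
\begin{equation}\label{eq:value}
\langle a',b'\rangle_{\psi_m}=\log\varepsilon'\Big(\sum_\ell m_\ell\Fr_{\mathfrak l}\Big).
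\end{equation}

\emph{Step 5: its values on inertia.} Let $\gamma\in G_\Omega$ and put $\tau=\gamma\sigma\gamma^{-1}$. This is an inertia element at a place above $q$, and it lies in $G_L\subset G_E$.

On $G_q$ the cocycles $a'$ and $b'$ are coboundaries of elements of $yM$ and $yM^*$, and $\sigma$ fixes these elements. Thus $a'(\sigma)=0$ and $b'(\sigma)=0$. Also $\varepsilon'(\sigma)=0$, by our normalization. We now use the identity $\tau\gamma=\gamma\sigma$ and the fact that $\tau$ acts on $M'$ as $1+y$. Applying $a'$ to the identity gives $a'(\tau)=-y\,a(\gamma)$. Applying $\varepsilon'$ to it and using \eqref{eq:eps} gives
$$\varepsilon'(\tau)=(a'(\tau),\tau\,b'(\gamma))=-(a(\gamma),b(\gamma)).$$
By the choice of $q$, the image of $\tau^{-1}$ in $A_q$ is a sum $\sum m_\ell\Fr_{\mathfrak l}$ over $\cQ\smallsetminus\{q,q'\}$ with $\sum m_\ell=0$. The family $m$ does not depend on $a'$ or $b'$. By \eqref{eq:value}, the character $\psi=\psi_m$ satisfies (iii).
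\end{proof}

The pairings in (iii) evaluate $a$ and $b$ at the same element, which is not enough when $T/\mm T\cong T^*[\mm]$. A second twist separates the two arguments.

\begin{prop}\label{prop:two}
Let $(R,\chi)$ be a twist and $M=T_W$. Apply Proposition \ref{prop:link} to $M$ to obtain $M'$, and then to $M'$ to obtain $M''$. Let $(R'',\chi'')$ be the resulting twist. Given $\gamma_0,\dots,\gamma_s\in G_\Omega$ and $r_1,\dots,r_s\in R$, there is a $\psi\in R''\otimes\Psi$ such that
$$\langle a'',b''\rangle_\psi=\log\Big(a(\gamma_0),\ \sum_{i=1}^sr_i\,b(\gamma_i)\Big)$$
for all $a''\in\Sel(M'')$ and $b''\in\Sel(M''^*)$. Here $a\in\Sel(M)$ and $b\in\Sel(M^*)$ are their reductions.
\end{prop}

\begin{proof}
Call a function $f$ of $(a'',b'')$ \emph{realizable} if it equals $\langle\,,\,\rangle_\psi$ for some $\psi\in R''\otimes\Psi$. By Corollary \ref{cor:formal}(i), the realizable functions form a $\ZZ/p^N$-module. It is stable under replacing $f(a'',b'')$ by $f(ra'',b'')$, for $r\in R''$. So it suffices to realize $\log(a(\gamma_0),b(\gamma_1))$.

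Let $a'$ and $b'$ be the reductions of $a''$ and $b''$ to $M'=M\oplus yM$ and to $M'^*$. By Proposition \ref{prop:link}(iii) for $M'$, the function $\log(a'(\gamma),b'(\gamma))$ is realizable for every $\gamma\in G_\Omega$. Both $a'$ and $b'$ are homomorphisms on $G_\Omega$. Hence
$$B(\gamma,\delta)=\log(a'(\gamma),b'(\delta))+\log(a'(\delta),b'(\gamma))$$
is realizable for all $\gamma,\delta\in G_\Omega$. Replacing $a''$ by $ya''$ in $B(\gamma_0,\gamma_1)$, we realize
\begin{equation}\label{eq:plus}
\log(a(\gamma_0),b(\gamma_1))+\log(a(\gamma_1),b(\gamma_0)).
\end{equation}

Next take $\sigma$ as in Proposition \ref{prop:link}(ii) for $M$, and let $\gamma=\sigma\gamma_0\sigma^{-1}\gamma_0^{-1}\in G_\Omega$. Then $a'(\gamma)=y\,a(\gamma_0)$ and $b'(\gamma)=-y\,b(\gamma_0)$. Therefore
\begin{equation}\label{eq:minus}
B(\gamma,\gamma_1)=\log(a(\gamma_0),b(\gamma_1))-\log(a(\gamma_1),b(\gamma_0)).
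\end{equation}
Since $p$ is odd, half the sum of \eqref{eq:plus} and \eqref{eq:minus} is realizable.
\end{proof}

\section{Applications}
Hypotheses \textbf{H.1}, \textbf{H.2} and \textbf{H.S} remain in force.

\subsection{Applications over $k$}\label{subsec:overk}
The following theorem implies Theorem A, by \S\ref{subsec:depth}. It shows that a single value of $N$ is enough.

\begin{thm}\label{thm:main}
Let $\PP\subset\cS_1$, and let $c_F\in H^1_\FF(F,T)$, $F\in\CC$, be a norm coherent family with $d_0=\ind(c_k)<\infty$. Suppose that $\PP\cap\cS_N$ has full exponent for some $N$ with $p^N\in\mm^{2d_0+1}$. Then $\len_\oo H^1_{\FF^*}(k,T^*)\leq d_0$.
\end{thm}

\begin{proof}
Put $\nu=2d_0+1$. Enlarge $S$ so that the ring of $S$-integers is principal, and impose the unramified condition at the new primes. This condition is saturated, and the Selmer groups do not change. Replace $\PP$ by $(\PP\cap\cS_N)\smallsetminus S$, and restrict the family to the smaller collection $\CC$. Now \eqref{eq:standing} holds.

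By \textbf{H.S}, a class $x\in H^1(k,T)$ lies in $H^1_\FF(k,T)$ as soon as $\pi^jx$ does. So the trivial twist $(\oo/\mm^\nu,1)$ has depth $d_0$.

Let $(R,\chi)$ be a twist and $M=T_W$. Say that $b\in\Sel(M^*)$ is \emph{generating} if the values $b(\gamma)$, $\gamma\in G_\Omega$, generate $M^*$ as an $R$-module. Suppose that the theorem is false. We will prove the following for $i=0,1,\dots,d_0+1$.
\begin{itemize}
\item[$(*_i)$] There are a twist $(R,\chi)$ of depth at most $d_0-i$, an $\oo$-module $Y$ of length $d_0+1-i$, and a generating class in $\Sel(T_{R\otimes_\oo Y}^*)$.
\end{itemize}
Depths are non-negative, so $(*_{d_0+1})$ is a contradiction.

\emph{Proof of $(*_0)$.} By assumption, $H^1_{\FF^*}(k,T^*)$ has a submodule of length $d_0+1$. Write it as $\bigoplus_j\oo\eta_j$, with $\oo\eta_j\cong\oo/\mm^{e_j}$ and $e_j\geq1$. Take the trivial twist and $Y=\bigoplus\oo/\mm^{e_j}$. Then $M=T_Y=\bigoplus T/\pi^{e_j}T$ and $M^*=\bigoplus T^*[\pi^{e_j}]$. Since $H^0(k,T^*)=0$, each $\eta_j$ comes from a unique class in $H^1(k,T^*[\pi^{e_j}])$. Together these classes form an element $b\in\Sel(M^*)$.

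The $\oo$-span of $b(G_\Omega)$ is stable under $G_k$. If it were not all of $M^*$, its annihilator in $M$ would contain a simple $\oo[G_k]$-submodule. By \textbf{H.1}, such a submodule is the image of $T/\mm T$ under a map $t\mapsto(u_j\pi^{e_j-1}t)_j$, where some $u_j\in\oo$ is a unit. Then $\sum u_j\pi^{e_j-1}\eta_j$ would be a non-zero class in $H^1(k,T^*[\mm])$ that vanishes on $G_\Omega$. This contradicts Lemma \ref{lem:basic}(ii). So $b$ is generating.

\emph{Proof that $(*_i)$ implies $(*_{i+1})$ for $i\leq d_0$.} Let $d$ be the depth of $(R,\chi)$, let $M=T_{R\otimes Y}$, and let $b$ be the generating class. Choose a submodule $Y_1\subset Y$ of colength one and an element $w\in Y\smallsetminus Y_1$. Put $M_1=T_{R\otimes Y_1}$. Since $R$ is free over $\oo/\mm^\nu$, we have $M_1\subset M$ and $M/M_1\cong T_{R/\pi}$.

Take $c^\circ_\chi$ and $\gamma_0$ from Lemma \ref{lem:divide}. The module $Y$ is killed by $\pi^{\nu-d}$, because $\nu-d\geq d_0+1$. So we may form the class
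$$a_0=c^\circ_\chi\otimes w\in\Sel(M),$$
and $a_0(\gamma_0)\notin M_1$. Choose $m^*\in M^*$ with
\begin{equation}\label{eq:mstar}
(M_1,m^*)=0,\qquad(a_0(\gamma_0),m^*)\neq0.
\end{equation}
As $b$ is generating, $m^*=\sum r_j\,b(\gamma_j)$ for some $r_j\in R$ and $\gamma_j\in G_\Omega$.

Let $M''=T_{R''\otimes Y}$ and $\psi$ be given by Proposition \ref{prop:two} for these data. By Proposition \ref{prop:link}(i), $b$ lifts to a class $b''\in\Sel(M''^*)$. For every $a''\in\Sel(M'')$, with reduction $a\in\Sel(M)$, we then have
\begin{equation}\label{eq:key}
\langle a'',b''\rangle_\psi=\log\,(a(\gamma_0),m^*).
\end{equation}
Let $(R^+,\chi^+)$ be the twist obtained from $(R'',\chi'')$ and $\psi$. We check that this twist and $Y_1$ satisfy $(*_{i+1})$.

Put $M_1''=T_{R''\otimes Y_1}$. If $a''$ comes from $\Sel(M_1'')$, then $a(\gamma_0)\in M_1$, and \eqref{eq:key} is zero by \eqref{eq:mstar}. By Corollary \ref{cor:formal}(ii) and (iii), the image of $b''$ in $\Sel(M_1''^*)$ lifts to a class $b^+\in\Sel(T_{R^+\otimes Y_1}^*)$. Modulo the kernel of $R^+\to R$, the class $b^+$ is the image of $b$ under the surjection $M^*\to M_1^*$. So $b^+$ is generating, by Nakayama's lemma.

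Finally, $c_{\chi^+}$ reduces to $c_\chi$, so $d(R^+,\chi^+)\leq d$. Suppose that equality holds. Then $c^\circ_{\chi^+}$ reduces to $c^\circ_\chi$, by the uniqueness in Lemma \ref{lem:divide}. Let $a''\in\Sel(M'')$ be the reduction of $c_{\chi^+}^\circ\otimes w\in\Sel(M''[\psi])$. The class $a''$ lifts, so $\langle a'',b''\rangle_\psi=0$ by \eqref{eq:lift}. But $a''$ reduces to $a_0$, so this contradicts \eqref{eq:mstar} and \eqref{eq:key}. Hence $d(R^+,\chi^+)\leq d-1$, as required.
\end{proof}

We now pass to rank $r$, by the method of \cite{buy}. The local functionals that this method needs are automatically available, because the places of $S$ split in every $F\in\CC$.

\begin{thm}\label{thm:rankr}
Assume \textbf{\textup{H.P}}. Let $\GG\supset\FF$ satisfy \textbf{\textup{H.S}}, and suppose that $H^1_s$ has rank $r\geq1$. For every Euler system $\{c_F\}$ of rank $r$ for $(T,\GG,\PP)$,
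$$\#H^1_{\FF^*}(k,T^*)\leq[\wedge^rH^1_s:\oo\cdot\mathrm{loc}^s(c_k)].$$
\end{thm}

\begin{proof}
Choose coordinates $\varphi_1,\dots,\varphi_r$ on $H^1_s$, each supported at a single place. Let $\mathcal L$ be the Selmer structure between $\FF$ and $\GG$ defined by $\varphi_2=\dots=\varphi_r=0$. It satisfies \textbf{H.S}.

For $F\in\CC$, localization maps $H^1_\GG(F,T)$ to $H^1_s\otimes\oo[\Delta_F]$. So the $\varphi_i$ give $\oo[\Delta_F]$-linear functionals on $H^1_\GG(F,T)$, compatible with corestriction. This module is $\oo$-free, because $H^0(k,T/\mm T)=0$ and $\Delta_F$ is a $p$-group. It therefore equals its own $\wedge_0^1$ (\cite[Proposition 1.2]{ru96}). Hence
$$c'_F=(\varphi_2\wedge\dots\wedge\varphi_r)(c_F)$$
lies in $H^1_\GG(F,T)$. It is killed by $\varphi_2,\dots,\varphi_r$, so $\{c'_F\}$ is an Euler system for $(T,\mathcal L,\PP)$.

The index in the statement is $\#\oo/\varphi_1(c'_k)\oo$, and we may assume that it is finite. Write $c_k'=\pi^du$, with $d=\ind(c'_k)$ and $u\in H^1_{\mathcal L}(k,T)$. Poitou--Tate duality (\cite[Theorem 2.3.4]{mr04}) gives an exact sequence
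$$H^1_{\mathcal L}(k,T)\stackrel{\varphi_1}{\lra}\oo\lra H^1_{\FF^*}(k,T^*)^\vee\lra H^1_{\mathcal L^*}(k,T^*)^\vee\lra0.$$
By Theorem A, the last module has length at most $d$. So the length of $H^1_{\FF^*}(k,T^*)$ is at most $\ord_\pi\varphi_1(u)+d=\ord_\pi\varphi_1(c'_k)$.
\end{proof}

\subsection{Applications over $k_\infty$}
Let $k_\infty$ be the cyclotomic $\ZZ_p$-extension of $k$. Put $\Lambda=\oo[[\Gal(k_\infty/k)]]\cong\oo[[x]]$ and $\TT=T\otimes\Lambda$. Set
$$\mathbf H^i=H^i(G_S,\TT),\qquad\mathbf H^2_{\mathrm{loc}}=\bigoplus_{v\in S}H^2(k_v,\TT),\qquad X_\infty=\ker(\mathbf H^2\to\mathbf H^2_{\mathrm{loc}}).$$
Thus $X_\infty$ is the dual of the strict Selmer group of $T^*$ over $k_\infty$. An \emph{Euler system for $(\TT,\PP)$} is a family of classes $c_F\in H^1(F,\TT)$, $F\in\CC$, that are unramified outside $S\cup\PP$ and satisfy \eqref{eq:ES}.

\begin{thm}\label{thm:iw}
Assume \textbf{\textup{H.P}}, and let $\{c_F\}$ be an Euler system for $(\TT,\PP)$ with $c_k\neq0$. Then $X_\infty$ is a torsion $\Lambda$-module, and $\chr(X_\infty)$ divides $\varphi(c_k)$ for every $\varphi\in\Hom_\Lambda(\mathbf H^1,\Lambda)$.
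\end{thm}

\begin{proof}
As in \S\ref{subsec:depth}, we may assume that the family is norm coherent. The complex $R\Gamma(G_S,\TT)$ is perfect and commutes with specialization \cite[Chapter 4]{nek}. Since $p$ is odd and $H^0(k,T/\mm T)=0$, it is represented by a map $C^1\to C^2$ of free $\Lambda$-modules of finite rank. In particular $\mathbf H^1\subset C^1$ is torsion-free. So some $\varphi$ has $g=\varphi(c_k)\neq0$, and we need only consider such $\varphi$.

The module $C^1/\mathbf H^1$ is torsion-free, so $\mathrm{Ext}^1_\Lambda(C^1/\mathbf H^1,\Lambda)$ is finite. Also $\mathbf H^2_{\mathrm{loc}}$ is finitely generated over $\oo$. Hence there is an ideal $J\subset\Lambda$ of finite index such that every element of $J\varphi$ extends to $C^1$, and $J\cdot\chr(\mathbf H^2_{\mathrm{loc}})\subset\Fitt(\mathbf H^2_{\mathrm{loc}})$.

Let $\rho:\Lambda\to\oo_\rho$ be an $\oo$-algebra homomorphism to the integers of a finite extension of $\Phi$. We exclude the finitely many values of $\rho(x)$ at which $g\cdot\chr(\mathbf H^2_{\mathrm{loc}})$ vanishes. The representation $T_\rho=\TT\otimes_\Lambda\oo_\rho$, with the relaxed conditions at $S$, satisfies all our hypotheses. By Poitou--Tate duality, $\mathbf H^2\to\mathbf H^2_{\mathrm{loc}}$ is surjective, and the kernel of $\mathbf H^2\otimes\oo_\rho\to\mathbf H^2_{\mathrm{loc}}\otimes\oo_\rho$ is dual to the dual Selmer group of $T_\rho$. Any element of $\oo_\rho$ that divides the specialization of $c_k$ also divides $\rho(Jg)$. So Theorem \ref{thm:main} gives
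$$\ord_p\rho(\Fitt\mathbf H^2)-\ord_p\rho(\Fitt\mathbf H^2_{\mathrm{loc}})\leq\ord_p\rho(Jg)<\infty.$$
In particular $\mathbf H^2$ and $X_\infty$ are torsion.

Let $f$ generate $\chr(X_\infty)$, and choose $n$ such that $p^n$ and $x^n$ lie in $J^2$. Since $\Fitt\mathbf H^2\subset f\cdot\chr(\mathbf H^2_{\mathrm{loc}})$, we obtain
$$\ord_p\rho(f)\leq\ord_p\rho(g)+n\cdot\min\{1,\ord_p\rho(x)\}.$$
Letting $\rho(x)$ approach each zero of $f$ shows that $f$ divides $g$ in $\Lambda[1/p]$. Letting $\ord_p\rho(x)$ tend to $0$ shows that the $\mu$-invariant of $f$ is at most that of $g$.
\end{proof}

\subsection{Cyclotomic units as universal norms}
Let $\theta$ be a non-trivial even Dirichlet character of order prime to $p$, with values in $\oo$. Let $L$ be the field that it cuts out. For an abelian $p$-extension $F/\QQ$, write $\mathcal E_F=(\oo_{FL}^\times\otimes\oo)^\theta$. Let $\mathcal C\subset\mathcal E_\QQ$ be the $\theta$-part of the cyclotomic units, and let $A=(\mathrm{Cl}_L\otimes\oo)^\theta$. The module $\mathcal E_\QQ$ is free of rank one. By the theorem of Mazur and Wiles \cite{mw} (see \cite[\S III.2]{r00}), we have $[\mathcal E_\QQ:\mathcal C]=\#A$.

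The following corollary is in the spirit of Coleman's conjecture on circular distributions \cite{bbds}, which concerns families defined at all conductors.

\begin{cor}\label{cor:units}
Let $\PP$ be a set of primes $\ell\equiv1\bmod p$ with $\theta(\ell)\neq0,1$. Suppose that $\{\ell\in\PP:\ell\equiv1\bmod p^N\}$ has full exponent for every $N$. Then
$$\mathcal C=\bigcap_F\mathrm{Norm}_{FL/L}\,\mathcal E_F,$$
where $F$ runs over the finite abelian $p$-extensions of $\QQ$ that are unramified outside $\PP$.
\end{cor}

\begin{proof}
The Euler factors $1-\theta(\ell)^{-1}$ for $\ell\in\PP$ are units. So the distribution relations show that $\mathcal C$ is contained in the intersection.

Conversely, let $u$ lie in the intersection. By compactness, $u$ is the bottom class of a norm coherent family. Take $T=\oo(1)\otimes\theta^{-1}$, and let $\FF$ be given by the local units. Then $H^1_\FF(F,T)=\mathcal E_F$ for $F\in\CC$, and $H^1_{\FF^*}(\QQ,T^*)\cong A^\vee$ (\cite[\S I.6]{r00}). Hypotheses \textbf{H.1}, \textbf{H.S} and \textbf{H.P} are clear. Hypothesis \textbf{H.2} holds because the Galois group in question is abelian and both residual characters are non-trivial. Theorem \ref{thm:main} gives $\ind(u)\geq\len_\oo A$. By the index formula, $u\in\mathcal C$.
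\end{proof}

\end{document}
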